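\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\be}{\beta}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{Spacings between integers having a very large prime factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the Poisson law conjectured for the primes holds once a small cofactor is allowed. If $P=x^{1-o(1)}$ and $x/P$ exceeds every fixed power of $\log x$, then the spacings between the integers near $x$ with a prime factor in $(P,2P]$ are exponentially distributed. These integers are as sparse as the primes. If $x/P$ tends to infinity arbitrarily slowly, their counts in short intervals follow a mixture of Poisson laws. We deduce a limit law for the largest prime factor of a product of $k$ consecutive integers.
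\end{abstract}

\maketitle

\section{Introduction}

Choose a residue class modulo each prime in an interval $(P,Q]$, independently and uniformly at random, and mark the integers that lie in a chosen class. Put
\begin{align*}
H=\Big(\sum_{P<p\le Q}\frac1p\Big)^{-1}.
\end{align*}
If $H\to\infty$ and $H=o(P)$, the marked integers have mean spacing about $H$, and a given block of $\la H$ integers contains none of them with probability
\begin{align*}
\prod_{P<p\le Q}\Big(1-\frac{\la H}{p}\Big)\sim e^{-\la}.
\end{align*}
A sequence is said to obey the Poisson law if, as in this model, a proportion $e^{-\la}$ of its spacings exceed $\la$ times the mean.

The primes are expected to obey this law. Gallagher \cite{gall} deduced it from the Hardy--Littlewood conjectures, and Freiberg, Kurlberg and Rosenzweig \cite{fkr} gave a similar conditional result for sums of two squares. The law has been proved for reduced residues \cite{hool}, for quadratic residues \cite{kr}, and for other sets given by the Chinese Remainder Theorem \cite{gk}. Khan \cite{khan} proved it for the integers $n\le x$ whose number of prime factors is within $(\log_2x)^{\de}$ of $\log_2x$, where $0<\de<1/2$ and $\log_j$ is the iterated logarithm. These unconditional proofs rest on the independence of congruence conditions. Khan's proof, for instance, discards the large prime factors, which barely affect membership in his set.

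We study a set in which membership is decided by a single prime factor almost as large as the integer itself. In the model above, choose the class $0$ for every prime. That is, let $\NN=\{N_1<N_2<\cdots\}$ be the set of positive integers having a prime factor in $(P,Q]$. We look at $\NN$ in $[x,2x]$, where $P$ and $Q$ are functions of $x$ with
\begin{align}\label{range}
2P\le Q\le x,\qquad y:=x/P\to\infty,\qquad \log y=o(\log x).
\end{align}
Its elements there have the form $ap$ with $p$ prime and $a\le 2y$. The prime number theorem gives
\begin{align*}
H\sim\frac{\log x}{\log (Q/P)},
\end{align*}
so for $Q=2P$ the set is slightly sparser than the primes. The excluded choice $P=x$, $Q=2x$ would give the primes themselves.

Let $\xi$ be uniformly distributed in $[x,2x]$. For a finite union $I$ of bounded intervals, of total length $|I|$, let $\NN_x(I)$ be the number of elements of $\NN$ in $\xi+HI$. We prove the following.

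\begin{theorem}\label{main}
Assume (\ref{range}) and
\begin{align}\label{range2}
\log y/\log_2x\to\infty.
\end{align}
Then for every fixed $I$, the distribution of $\NN_x(I)$ tends to the Poisson distribution with mean $|I|$. For every fixed $\la>0$,
\begin{align*}
\frac{\#\{i:\ x<N_i\le 2x,\ N_{i+1}-N_i>\la H\}}{\#\{i:\ x<N_i\le 2x\}}\to e^{-\la}.
\end{align*}
\end{theorem}

\noindent Condition (\ref{range2}) is used only to show that $\NN$ has the expected density in almost all longer intervals. The Poisson behaviour itself appears as soon as the cofactor is unbounded.

\begin{theorem}\label{mixed}
Assume only (\ref{range}). Every sequence of $x\to\infty$ has a subsequence with the following property. For each $I$ there is a random variable $L\ge0$ with mean $|I|$ such that, along the subsequence,
\begin{align*}
\Prob\big(\NN_x(I)=j\big)\to\E\,\frac{e^{-L}L^j}{j!}\qquad(j=0,1,2,\ldots).
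\end{align*}
\end{theorem}

\noindent Taking $Q=x$ gives a limit law for the largest prime factor, denoted $P^+$, of a product of consecutive integers.

\begin{corollary}\label{cor}
Fix $\la>0$, and let $k=k(x)\to\infty$ with $k=o(\log x/\log_2x)$. Then
\begin{align*}
\frac1x\#\Big\{n\le x:\ P^+\big((n+1)\cdots(n+k)\big)\le n^{1-\la/k}\Big\}\to e^{-\la}.
\end{align*}
If only $k\to\infty$ and $k=o(\log x)$, the left side is at least $e^{-\la}-o(1)$.
\end{corollary}

This range of $k$ lies between two classical problems. For fixed $k$, one expects $P^+(n+1),\ldots,P^+(n+k)$ to be independent. Erd\H{o}s and Pomerance \cite{ep} conjectured this for $k=2$, and that case was recently proved by OpenAI \cite{dickman}. For $k\asymp\log x$ we are back at Gallagher's problem. Hildebrand \cite{hild} showed, for fixed $k$, that strings of $k$ consecutive $n^{\al}$-smooth integers have positive lower density when $\al>e^{-1/(k-1)}$, which corresponds to $\la\le1$.

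The existence of integers with a very large prime factor in almost all short intervals follows from work of Matom\"aki and Radziwi{\l}{\l} \cite{mr} and Ter\"av\"ainen \cite{tera}. Those methods need intervals much longer than the mean spacing. At the mean spacing, the $r$-th moment of $\NN_x(I)$ counts $r$-tuples of primes with $a_1p_1,\ldots,a_rp_r$ all within $O(\log x)$ of each other. Thus Theorem \ref{main} is a form of the Hardy--Littlewood conjectures of every order, averaged over small coefficients and shifts. We know of no earlier result of this kind. We obtain no rate of convergence, and we prove nothing about the primes themselves.

The proof does not evaluate the moments directly. It uses two properties of $\NN$: invariance under multiplication by a fixed integer, and the upper bound sieve. Theorem \ref{crit} says that these two properties alone force a mixture of Poisson laws.

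Several ideas are borrowed. Tao \cite{tao} combined dilation invariance with entropy. Divisibility graphs were developed by Helfgott and Radziwi{\l}{\l} \cite{hr} and Pilatte \cite{pil}. Multipliers with unusually many prime factors are used in \cite{pd} to raise the degree of such a graph; see also \cite{licht}. Conditioning on a small random sample goes back to \cite{mont}, and our use of it resembles the method of containers \cite{bms,st}. Section \ref{sec4} adapts the argument of \cite{mr}, in the manner of \cite{goud,mr2,tera}.

The letters $p$ and $q$ always denote primes.

\section{Dilations of the limiting point process}

Here we reduce the results above to a statement about point processes and a law of large numbers. Let $\Zh=\prod_p\mathbb Z_p$, with Haar probability measure $\mu$. We write points of $\R\times\Zh$ as $z=(t,u)$. The symbols $\dd z$ and $|S|$ refer to the product of Lebesgue measure and $\mu$. For a positive integer $d$, the map $z\mapsto d\cdot z=(dt,du)$ is injective and preserves measure.

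A point process $\Xi$ on $\R\times\Zh$ has correlation functions $\rho_r$ if, for all measurable $f\ge0$,
\begin{align*}
\E\sum_{\substack{z_1,\ldots,z_r\in\Xi\\ \text{distinct}}}f(z_1,\ldots,z_r)=\int f\rho_r\dd z_1\cdots\dd z_r.
\end{align*}
We write $\rho_r[\phi]$ for this quantity when $f=\phi(z_1)\cdots\phi(z_r)$, and $\Xi(S)$ for the number of points of $\Xi$ in $S$. The next theorem is proved in Section \ref{sec3}.

\begin{theorem}\label{crit}
For each rational $s>0$, let $\Xi_s$ be a point process on $\R\times\Zh$ with correlation functions $\rho_{s,r}$. Suppose there is $C\ge1$ such that for all $s,s'$ and all positive integers $r,d$ we have, almost everywhere,
\begin{itemize}
\item[(A)] $\rho_{s,1}=1$ and $\rho_{s,r}\le C^rr!$;
\item[(B)] $\rho_{ds,r}(d\cdot z_1,\ldots,d\cdot z_r)=\rho_{s,r}(z_1,\ldots,z_r)$;
\item[(C)] $|\rho_{s',r}-\rho_{s,r}|\ll_r|\log(s'/s)|$.
\end{itemize}
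Let $I$ be a finite union of bounded intervals. Then $\Xi_1(I\times\Zh)$ has a mixed Poisson distribution with mean $|I|$. This distribution is Poisson if also
\begin{itemize}
\item[(D)] $s^{-1}\Xi_s(sI\times\Zh)\to|I|$ in probability as $s\to\infty$.
\end{itemize}
\end{theorem}

To apply this we need two sieve estimates.

\begin{lemma}\label{pairs}
Let $a,a'\le x^{1/10}$, $N\ge x^{1/2}$ and $L>0$. The number of pairs of primes $p,p'>x^{1/2}$ with $ap\le N$ and $0<|ap-a'p'|\le L$ is
\begin{align*}
\ll\frac{NL}{\varphi(a)\varphi(a')\log^2x}.
\end{align*}
\end{lemma}

\proof Write $g=(a,a')$, $a=ga_1$ and $a'=ga_2$. Then $a_1p-a_2p'=k$ with $0<|k|\le L/g$. For given $k$, the integer solutions are parametrized by an interval of length $N/(ga_1a_2)\ge x^{3/10}$. Each prime $q\le x^{1/10}$ excludes two classes of the parameter if $q\nmid a_1a_2k$, and at least one class otherwise. By the upper bound sieve, the number of solutions in primes is
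\begin{align*}
\ll\frac{N}{g\,\varphi(a_1)\varphi(a_2)\log^2x}\cdot\frac{|k|}{\varphi(|k|)}.
\end{align*}
Sum over $k$ and use $\varphi(ga_i)\le g\varphi(a_i)$.
\endproof

For rationals $0<s<s'\le2s$, take $\xi$ uniform in $[sx,s'x]$ and form the point process
\begin{align}\label{process}
\big\{\big((n-\xi)/H,\ n\big):\ n\in\NN\big\}\subset\R\times\Zh.
\end{align}

\begin{lemma}\label{sieve}
Assume (\ref{range}). Every sequence of $x\to\infty$ has a subsequence along which, for all $s$ and $s'$, the process (\ref{process}) converges in distribution. Each limit $\Xi_{s,s'}$ satisfies {\rm(A)} with an absolute constant $C$.
\end{lemma}

\proof An integer of size $O(x)$ has at most one prime factor above $P$. So for fixed $M$, the number of elements of $\NN\cap[sx,s'x]$ in a given class modulo $M$ is
\begin{align}\label{count}
\frac{(s'-s)x}{MH}+O\Big(\frac{Q}{\log x}\Big)\sim\frac{(s'-s)x}{MH}.
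\end{align}
The error is negligible because $Q\le x/\sqrt y$ or $Q/P\ge\sqrt y$. Hence the intensity of (\ref{process}) tends to $\dd z$. This gives tightness, and a diagonal argument gives the subsequence.

Restrict $t$ to a fixed bounded interval. The integers $n=ap$ that occur have $sx/(2Q)\le a\le3sx/P$, and $\sum1/\varphi(a)\ll\log(Q/P)$ over this range. By Lemma \ref{pairs} the expected number of pairs of points is bounded. The counts are therefore uniformly integrable, and the limit has $\rho_1=1$. If a prime $q$ divides two of these integers, then $q\ll H$, so $q$ divides both cofactors. By Lemma \ref{pairs} again, this happens for some $q>w$ with probability $O(1/w)$.

Fix $r$, let $w$ be a large fixed integer, and put $M=\prod_{p\le w}p^w$. Call a class modulo $M$ regular if it is not divisible by $p^w$ for any $p\le w$. Fix bounded intervals $I_1,\ldots,I_r$ and regular classes $c_1,\ldots,c_r$. We bound the expected number of tuples of distinct $n_i\in\NN$ such that $n_i\in\xi+HI_i$, $n_i\equiv c_i\pmod M$, and no two $n_i$ share a prime factor above $w$.

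Write $n=\lfloor\xi\rfloor$ and $n_i=n+h_i=\sigma_ia_ip_i$. Here $p_i\in(P,Q]$, and $\sigma_i$ is the $w$-smooth part of $n_i$, which is determined by $c_i$. The $a_i$ are coprime to each other and to $M$. Fix $n\bmod M$, the $h_i$ and the $a_i$. Then $n$ runs over a progression of length
\begin{align*}
N\sim\frac{(s'-s)x}{Ma_1\cdots a_r}=x^{1-o(1)}.
\end{align*}
Put $R=x^{1/(7r)}$. For each prime $p\in(w,R]$ not dividing $a_1\cdots a_r$, the integer $n$ avoids $\nu_p\le r$ classes modulo $p$. We have $\nu_p=r$ unless $p$ divides some $h_i-h_j$ with $i\ne j$.

Let $m$ be a random squarefree product of these primes, containing each $p$ independently with probability $\nu_p/p$. The large sieve bounds the number of $n$ by
\begin{align*}
\frac{N+x^{2/3}}{\Prob(m\le x^{1/3})}\prod_p\Big(1-\frac{\nu_p}p\Big).
\end{align*}
Since $\E\log m\le\frac16\log x$, the probability here is at least $1/2$. So the number of $n$ is at most
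\begin{align*}
3N\prod_{w<p\le R}\Big(1-\frac1p\Big)^r\prod_i\gamma(a_i)\prod_{i<j}\gamma(h_i-h_j),\qquad
\gamma(k)=\prod_{p|k,\ p>w}\Big(1-\frac1p\Big)^{-r}.
\end{align*}

On each class modulo $M$, the function $\gamma^{r^2}$ has mean value $\prod_{p>w}(1+O_r(p^{-2}))\le2$. Each $h_i$ takes $\sim H|I_i|/M$ values. By the inequality of the means, the average of $\prod_{i<j}\gamma(h_i-h_j)$ over distinct $h_i$ is at most $2+o(1)$. Each $a_i$ lies in an interval whose endpoints have ratio $6Q/P$, whose left endpoint is $\gg1$, and whose right endpoint tends to infinity. Therefore
\begin{align*}
\sum_{a_i}\frac{\gamma(a_i)}{a_i}\le(2+o(1))\log\frac{6Q}{P}\prod_{p\le w}\Big(1-\frac1p\Big).
\end{align*}
Summing also over $n\bmod M$, we find that the expected number of tuples is at most
\begin{align*}
(6+o(1))\prod_{i=1}^r\bigg(\frac{2H|I_i|}{M}\log\frac{6Q}P\prod_{p\le R}\Big(1-\frac1p\Big)\bigg)\le C^rr!\prod_{i=1}^r\frac{|I_i|}M.
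\end{align*}

Now take any $r$ sets of the form (interval)$\times$(residue class), and let $Z$ count the tuples of distinct points of (\ref{process}) in their product $\Pi$. Choose $w$ so large that the moduli divide $M$. All these tuples are of the kind just counted, outside an event whose probability tends to $0$ when $x\to\infty$ and then $w\to\infty$. Hence $\limsup\E\min(Z,Z_0)\le C^rr!\,|\Pi|$ for every fixed $Z_0$. This gives (A) for the limit.
\endproof

The following law of large numbers is proved in Section \ref{sec4}.

\begin{theorem}\label{lln}
Assume (\ref{range}) and (\ref{range2}). For each $\ep>0$ there is $h_0$ such that, for all fixed $h\ge h_0$ and $s\ge1$,
\begin{align*}
\limsup_{x\to\infty}\frac1{sx}\int_{sx}^{2sx}\Big|\frac1h\#\big(\NN\cap(\xi,\xi+hH]\big)-1\Big|\dd\xi\le\ep.
\end{align*}
\end{theorem}

We now deduce the results of the introduction. Pass to the subsequence of Lemma \ref{sieve} and put $\Xi_s=\Xi_{s,2s}$. These processes satisfy (A). For $d\le P$ we have $dn\in\NN$ if and only if $n\in\NN$. So the part of $\Xi_{ds}$ in $\R\times d\Zh$ is distributed as $d\cdot\Xi_s$, which gives (B). If $s<s'<2s$, then $\Xi_s$ and $\Xi_{s'}$ are mixtures of $\Xi_{s,s'}$, $\Xi_{s',2s}$ and $\Xi_{2s,2s'}$, and both give the middle process weight $1-O(s'/s-1)$. Together with (A) this gives (C). Theorem \ref{mixed} now follows from Theorem \ref{crit}.

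The processes $\Xi_s$ are invariant in law under translation of $t$. So under (\ref{range2}), Theorem \ref{lln} and Fatou's lemma give (D). Every subsequential limit of $\NN_x(I)$ is then Poisson, which is the first part of Theorem \ref{main}.

For the second part take $I=(0,\la]$, and compute the measure of the set of $\xi$ with $\NN_x(I)=0$. By (\ref{count}) the gaps containing $x$ and $2x$ have length $o(x)$, so
\begin{align*}
\frac Hx\sum_{x<N_i\le2x}\max\Big(\frac{N_{i+1}-N_i}H-\la,\ 0\Big)\to e^{-\la}.
\end{align*}
The left side is convex in $\la$, so its right derivative tends to $-e^{-\la}$. The sum has $\sim x/H$ terms, and the assertion follows.

For Corollary \ref{cor} take $P=x^{1-\la/k}$ and $Q=x$. Then $y=x^{\la/k}$ and $k\sim\la H$. Only $O(x/\log x)=o(x/k)$ integers up to $3x$ have a prime factor in $(P,2P]$ or above $x$. So the proportion of $n\in(x,2x]$ counted in the corollary is $\Prob(\NN_x((0,\la])=0)+o(1)$. Apply Theorem \ref{main}, or Theorem \ref{mixed} with $\E e^{-L}\ge e^{-\la}$, and sum over dyadic ranges.

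\section{Proof of Theorem \ref{crit}}\label{sec3}

We will show that the correlation functions behave like the moments of a random variable.

\begin{proposition}\label{prop}
Assume {\rm(A)}, {\rm(B)} and {\rm(C)}. Let $\phi(t,u)=1_I(t)g(u)$, where $I$ is a finite union of bounded intervals and $g$ is real and locally constant. For every $s$, every $k\ge2$ and every $\ep>0$, there is a real random variable $L$ with
\begin{align*}
\big|\rho_{s,r}[\phi]-\E L^r\big|\le\ep\qquad(1\le r\le k).
\end{align*}
If $g\ge0$, we may take $L\ge0$.
\end{proposition}

We first check that this implies the theorem. Take $s=1$ and $g=1$, let $k\to\infty$ and $\ep\to0$, and pass to a weak limit. We obtain $L\ge0$ with $\E L^r=\rho_{1,r}[\phi]\le(C|I|)^rr!$ for all $r$. So $\Xi_1(I\times\Zh)$ has the same factorial moments as a Poisson variable with random mean $L$. Both generating functions are analytic near $1$, so the two distributions agree.

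It remains to show that (D) makes $L$ constant. Define a quadratic form on locally constant functions by
\begin{align*}
\mathcal Q_s(g)=\frac1{s^2}\iint_{(sI\times\Zh)^2}\big(\rho_{s,2}(z,z')-1\big)g(u)g(u')\dd z\dd z'.
\end{align*}
Proposition \ref{prop} with $k=2$ shows that $\mathcal Q_s\ge0$. By (A), its trace on the functions of $u\bmod M$ is $O(1)$, uniformly in $M$. Put $f(s)=\mathcal Q_s(1)^{1/2}$. By (B) we have $\mathcal Q_s(p1_{p|u})=f(s/p)^2$. The functions $g_p=(p1_{p|u}-1)/\sqrt{p-1}$ are orthonormal, so
\begin{align}\label{tk}
\sum_p\frac{(f(s/p)-f(s))^2}p\le\sum_p\mathcal Q_s(g_p)<\infty.
\end{align}

Fix $s$, $s'$ and $\ep>0$. For large $j$, each of the intervals $s(1+\ep)^j[1,1+\ep)$ and $s'(1+\ep)^j[1,1+\ep)$ has $\sum1/p\gg1/j$. By (\ref{tk}), for some $j$ they contain primes $p$ and $p'$ respectively with
\begin{align*}
|f(s/p)-f(s)|\le\ep,\qquad|f(s'/p')-f(s')|\le\ep.
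\end{align*}
The ratio of $s/p$ to $s'/p'$ is $1+O(\ep)$, and $f$ is uniformly continuous in $\log s$ by (A) and (C). Hence $f$ is constant. The variance of $s^{-1}\Xi_s(sI\times\Zh)$ is $f(s)^2+|I|/s$. By (D), and the bound on third moments given by (A), this tends to $0$. Thus $f=0$, and the variance $f(1)^2$ of $L$ vanishes.

The plan for Proposition \ref{prop} is as follows. By (B), one process $\Xi_D$ contains many copies of $\Xi_1$, one for each integer $d$ near $D$. We choose these copies so that each point lies in a great many of them. A very sparse sample of the points then suffices to estimate averages over the copies through a given point. The variable $L$ will be the expected count in one copy, given the sample. The main difficulty is to show that the sample does not reveal where the other points are.

We begin with the choice of the integers $d$. Let $w$ be a large integer, and put
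\begin{align*}
\ell=\log w,\qquad D=w^2,\qquad\mathcal B=\{2^{-i}:\ i\ge0,\ 2^{-i}\ge\ell^{-1/2}\}.
\end{align*}
Let $\be_0=\min\mathcal B$ and $w_0=w^{\be_0}$. For $\be\in\mathcal B$, write $d\sim_\be d'$ if every prime above $w^\be$ divides $d$ and $d'$ to the same power. For a fixed integer $b\ge1$, let $V$ be the set of $v\in\Zh$ divisible by exactly $b$ primes in $(w,D]$, each to the first power. Then $\theta=\mu(V)$ tends to a positive limit as $w\to\infty$.

\begin{lemma}\label{family}
Let $A\ge2$ be an integer and let $0<\ep<1/10$. There are $b$ and $c$ for which the following holds for all large $w$. There is a probability distribution $(\pi_d)$ on the $D$-smooth integers $d\in[D,(1+\ep)D]$ having exactly one prime factor above $w$, counted with multiplicity. For $d$ in its support there are Borel sets $U_d\subset dV$. Writing
\begin{align*}
U=\bigcup_dU_d,\qquad\de(u)=\sum_{d:\ u\in dV}\pi_d,
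\end{align*}
we have:
\begin{itemize}
\item[(i)] $\sum_d\pi_d\,\mu(V\setminus d^{-1}U_d)\le4\ep\theta$;
\item[(ii)] $\mu(U)\ge1/w$, and $\de(u)\le\ell^4/(D\mu(U))$ for $u\in U$;
\item[(iii)] each $u\in U$ has at most $c\log\ell$ prime factors up to $D$, counted with multiplicity;
\item[(iv)] for $u\in U_d$ and $\be\in\mathcal B$,
\begin{align*}
\sum_{d'\sim_\be d,\ u\in d'V}\pi_{d'}\le\ep^2\be^A\de(u).
\end{align*}
\end{itemize}
\end{lemma}

\proof Put $J=4^{A+2}$, and let $\tau_J$ be the $J$-fold divisor function. Take three independent random variables: a $w$-smooth integer $h$ with probability proportional to $\tau_J(h)/h$, a prime $q\in(w,D]$ with probability proportional to $1/q$, and a uniform element $v$ of $V$. Put $d=qh$ and $u=dv$. Let $\chi$ be the event $D\le d\le(1+\ep)D$, and let $(\pi_d)$ be the law of $d$ given $\chi$. In this proof, implied constants may depend on $A$ and $\ep$, but not on $b$.

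The prime number theorem gives $\Prob(\chi\mid h)\ll1/\ell$ for all $h$, with a matching lower bound when $2\le h\le\sqrt w$. That range of $h$ has probability $\gg1$. Hence $\Prob(\chi)\asymp1/\ell$, and
\begin{align}\label{cond}
\E(Z\mid\chi)\ll\E Z\quad\text{for every function $Z\ge0$ of $(h,v)$.}
\end{align}

With respect to counting measure and $\mu$, the pair $(d,u)$ has density $\kappa\tau_J(h)1_{dV}(u)$ for some constant $\kappa\le1$. So given $u$, the prime $q$ and the exponents of the different primes in $h$ are independent. Given $u$, a prime $p\le w$ with $p\,\|\,u$ divides $h$ with probability $J/(J+1)$. Let $d'=q'h'$ be a second copy of $d$, conditionally independent given $u$, and let $\chi'$ be the corresponding event. Let $u_0$ be the $w$-smooth part of $u$.

We define $U_d$ as the set of $u\in dV$ satisfying five conditions.
\begin{itemize}
\item[(a)] No prime in $(w_0,D]$ divides $u$ twice.
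\item[(b)] The integer $u_0$ has at most $2(J+1)\log\ell$ prime factors with multiplicity, and $\log\tau_{J+1}(u_0)$ is within $\log\ell$ of its expectation.
\item[(c)] For each $\be=2^{-i}\in\mathcal B$, at least $i/2-i_0$ primes in $(w^\be,w]$ divide $v$.
\item[(d)] $\Prob(\chi'\mid u)\ge\ep\Prob(\chi)$.
\item[(e)] For each $\be\in\mathcal B$, $\Prob(\chi',\ d'\sim_\be d\mid d,u)\le b^{-1/2}\be^A\Prob(\chi)$.
\end{itemize}
We estimate the probability, given $\chi$, that each of them fails.

For (a) it is $O(\ell/w_0+b\ell/w)=o(1)$. The two quantities in (b) are sums of independent variables with variance $O(\log\ell)$, and the first has mean $(J+1)\log\ell+O(1)$. By Chebyshev's inequality and (\ref{cond}), (b) fails with probability $o(1)$.

Let $N$ count the primes in (c). Then $\E(3/4)^N\ll2^{-i/4}$, so
\begin{align*}
\Prob(N<i/2-i_0)\ll(3/4)^{i_0}(8/9)^{i/4}.
\end{align*}
As $v$ is independent of $\chi$, we can fix $i_0=i_0(\ep)$ so that (c) fails with probability at most $\ep$. Condition (d) fails with probability at most $\ep$, because $\Prob(\chi'\mid u)=\Prob(\chi\mid u)$.

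For (e), let $h_\be$ and $h'_\be$ be the $w^\be$-smooth parts of $h$ and $h'$. Suppose that $\chi$, (a) and (c) hold. The event in (e) requires three things: that $q'=q$, that the primes in (c) do not divide $h'$, and that $|\log(h'_\be/h_\be)|\le1$. These are conditionally independent, and $J^{-i/2}=\be^{A+2}$. So the probability in (e) is
\begin{align*}
\ll b^{-1}\be^{A+2}Z_\be,\qquad Z_\be=\Prob\big(|\log(h'_\be/h_\be)|\le1\ \big|\ d,u\big).
\end{align*}
Note that $Z_\be$ is a function of $(h,v)$. For $|t|\le1$, the characteristic function of $\log(h'_\be/h_\be)$ is
\begin{align*}
\prod_{p\le w^\be}\Big(1-\frac{2J}{J+1}\cdot\frac{1-\cos(t\log p)}p+O\Big(\frac1{p^2}\Big)\Big)\ll(1+|t|\be\ell)^{-3/2}.
\end{align*}
Integrating over $|t|\le1$ and using Esseen's concentration inequality gives $\E Z_\be\ll1/(\be\ell)$. By (\ref{cond}) and Markov's inequality, the probability that (a) and (c) hold while (e) fails is $\ll b^{-1/2}\sum_\be\be$. This is at most $\ep$ for large $b$. We have proved (i).

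Statement (iii) follows from (a) and (b). Given $u$ and $\chi'$, the law of $d'$ is proportional to $d'\pi_{d'}1_{d'V}(u)$. So (d) and (e) give (iv), provided that $2b^{-1/2}\le\ep^3$.

On $U$ the density of $u$ is $f(u)=\kappa(b+1)\tau_{J+1}(u_0)$. By (b) it varies there by a factor of at most $\ell^2$, so $f\le\ell^2/\mu(U)$. Since $\de(u)\le f(u)/(D\Prob(\chi))$, the bound for $\de(u)$ follows. Finally, $f\le\ell^{O(1)}$ on $U$ and $\int_Uf\dd\mu\ge\Prob(\chi)/2$. This gives $\mu(U)\ge\ell^{-O(1)}\ge1/w$.
\endproof

We now set up the proof of Proposition \ref{prop}. The hypotheses are unchanged if all indices $s$ are multiplied by a fixed rational, so we take $s=1$. We may assume that $|I|>0$ and $|g|\le1$. Apply Lemma \ref{family} with $A=600k^2$, and put
\begin{align*}
K=\ell^{10k},\qquad n=\lceil K^4\rceil,\qquad\eta=K^{-12}.
\end{align*}
From now on $o(1)$ refers to $w\to\infty$. The constant in a term $O(\ep)$ is independent of $\ep$ and $b$. Other constants may depend on them unless we say otherwise.

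Define
\begin{align*}
W=DI\times U,\qquad B_d=DI\times U_d,\qquad\phi_d(z)=\theta^{-1}1_{B_d}(z)\,g(u/d).
\end{align*}
From the definitions and Lemma \ref{family}(ii),
\begin{align}\label{sizes}
|B_d|\le\theta|I|,\qquad\int_W\de(u)\dd z\le\theta|I|,\qquad w\ll|W|\ll D,\qquad\de(u)\ll\frac{\ell^4}{|W|}.
\end{align}

By (B), $\rho_{D,r}[\phi_d]=\rho_{D/d,r}[\phi_d']$, where $\phi'_d(z)=\phi_d(d\cdot z)$. This function has $L^1$ norm at most $|I|$. By Lemma \ref{family}(i), its $L^1$ distance from $\theta^{-1}1_V\phi$ is $O(\ep)$ on average over $d$. Moreover $\rho_{1,r}[\theta^{-1}1_V\phi]\to\rho_{1,r}[\phi]$. Indeed, $1_V$ depends only on primes above $w$, we have $\theta\gg1$, and an integrable function can be approximated by functions depending on finitely many primes. Using (A) and (C), we obtain
\begin{align}\label{copies}
\sum_d\pi_d\,\rho_{D,r}[\phi_d]=\rho_{1,r}[\phi]+O(\ep)+o(1)\qquad(1\le r\le k).
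\end{align}

By (A) we have $\E\binom{\Xi_D(B_d)}r\le(C|I|)^r$, so $\Xi_D(B_d)$ has an exponential tail. Let $\Xi$ be the restriction of $\Xi_D$ to $W$, replaced by the empty set if some $B_d$ contains more than $\ell^2$ points. That event has probability $o(1)$, so by Cauchy--Schwarz (\ref{copies}) remains true for $\Xi$. The correlation functions of $\Xi$ are at most those of $\Xi_D$. We now have $\Xi(B_d)\le\ell^2$ and $\Xi(W)\le D^2$ always.

Let $F_1,\ldots,F_n$ be random subsets of $\Xi$, each point being put in each $F_i$ independently with probability $\eta$. Let $\FF_i$ be the $\sigma$-algebra generated by $F_1,\ldots,F_i$, and define the random measures
\begin{align*}
\Lambda_i=\E(\Xi\mid\FF_i)\qquad(0\le i\le n).
\end{align*}
We use regular conditional distributions throughout, and regard $\FF_i$-measurable objects as everywhere defined functions of $(F_1,\ldots,F_i)$.

For $w_0<p\le D$, the \emph{cell} $B_{d,p}$ is the set of $z\in B_d$ with $dp\mid u$. Cells are indexed by the pairs $(d,p)$, and $|B_{d,p}|\le|I|/p$. By Lemma \ref{family}(iii), a point lies in at most $\ell$ cells with a given $d$, and in $\ell^{O(1)}$ cells altogether.

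The next lemma says that $\Xi$ nearly avoids any tiny set that can be described by the samples and a little further information.

\begin{lemma}\label{container}
Let $\mathcal A$ be an $\FF_n$-measurable set of cells. For each $\MM\subset\mathcal A$, let $S_\MM\subset W$ be an $\FF_n$-measurable random set with $|S_\MM|\le D^{-3}$. Then for any random $\MM\subset\mathcal A$, which may depend on $\Xi$, and any $0<\gamma<1$,
\begin{align*}
\E\,\Xi(S_\MM)\le O(K^{-4}|W|)+\gamma\,\E\#\mathcal A+\frac{\log(1/\gamma)}{\ell}\,\E\#\MM.
\end{align*}
\end{lemma}

\proof A description of a finite set $F$ consists of sets $F_1,\ldots,F_n$ with union $F$, together with a subset $\MM$ of the resulting $\mathcal A$. Give it the weight
\begin{align*}
\varpi=2^{-n\#F}\gamma^{\#\MM}(1+\gamma)^{-\#\mathcal A}.
\end{align*}
For each $F$ the weights sum to at most $1$. Put $R=D^2$. Sum $\varpi R^{\#F'-\#F}$ over all $F\subset\Xi$, all descriptions of $F$, and all $F'\subset(\Xi\setminus F)\cap S_\MM$. By (A), the expectation of this sum is at most
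\begin{align*}
\sum_{i,j\ge0}\frac{C^{i+j}(i+j)!}{i!\,j!}\Big(\frac{|W|}R\Big)^i\big(RD^{-3}\big)^j=\sum_{r\ge0}\Big(\frac{C|W|}R+\frac CD\Big)^r\le2.
\end{align*}
Keep only the term with the true samples, the given $\MM$ and the largest $F'$. This gives $\E\,\varpi R^{\Xi(S_\MM)-2\#F}\le2$. By Jensen's inequality,
\begin{align*}
\E\,\Xi(S_\MM)\le2\,\E\#F+\frac{\log2+\E\log(1/\varpi)}{\log R}.
\end{align*}
Since $\E\#F\le n\eta|W|$, $n^2\eta\ll K^{-4}$ and $|W|\gg w$, the lemma follows.
\endproof

Call a cell \emph{heavy at time $i$} if $\Lambda_{i'}(B_{d,p})\ge K^{-2}$ for some $i'\le i$. Let $B_d^i$ be what remains of $B_d$ when the cells $B_{d,p}$ that are heavy at time $i$ are removed. We show that little is lost in this way.

\begin{lemma}\label{heavy}
For $1\le r\le k$, let $Z_d$ count the tuples of distinct points $z_1,\ldots,z_r\in\Xi\cap B_d$ with $z_1\notin B_d^n$. Then
\begin{align*}
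\theta^{-r}\sum_d\pi_d\,\E Z_d=O(\ep)+o(1).
\end{align*}
\end{lemma}

\proof Call $z\in\Xi$ \emph{rigid} if some probability distribution $\nu$ on $\{d:\ z\in B_d\setminus B_d^n\}$ gives each $\sim_\be$ class mass at most $\be/600$, for every $\be\in\mathcal B$. Let $\mathcal R$ be the number of rigid points. We first prove that
\begin{align}\label{rigid}
\E\mathcal R\ll K^{-4}|W|.
\end{align}

Put $j=\lceil\ell^{3/4}\rceil$. A \emph{star} is a sequence of cells $B_{d_1,p_1},\ldots,B_{d_j,p_j}$ such that, for every nonempty $\mathcal I\subset\{1,\ldots,j\}$,
\begin{align}\label{star}
\operatorname{lcm}(d_ip_i:\ i\in\mathcal I)\ge D^{1+10\#\mathcal I/j}.
\end{align}
Its \emph{core} is the intersection of its cells. Let $\mathcal A$ be the set of cells that are heavy at time $n$.

Every rigid point $z$ lies in the core of a star made of cells of $\mathcal A$. To see this, choose for each $d$ in the support of $\nu$ a cell $B_{d,p(d)}\in\mathcal A$ containing $z$. For a $D$-smooth divisor $m$ of $u$, let $\mathcal D_m$ be the set of these $d$ with $d\,p(d)\mid m$. Suppose $\mathcal D_m$ is nonempty, and write $m=Dw^\sigma$, so that $\sigma>\be_0$. Every $d\in\mathcal D_m$ has $m/d\le w^\sigma$. If $\sigma\le1$, then $\mathcal D_m$ lies in one $\sim_\be$ class, where $\sigma\le\be<2\sigma$. If $\sigma>1$, then $m$ has at most $1+\sigma$ prime factors above $w$, so $\mathcal D_m$ meets at most $2\sigma$ classes of $\sim_1$. In both cases $\nu(\mathcal D_m)\le\sigma/300$.

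Draw $d_1,\ldots,d_j$ independently from $\nu$. The probability that more than $j\sigma/20$ of them lie in $\mathcal D_m$ is at most
\begin{align*}
(e/15)^{j\sigma/20}\le\exp(-\ell^{1/4}/20).
\end{align*}
There are only $\ell^{O(1)}$ choices of $m$, so some draw avoids all these events. Taking $m$ to be the least common multiple in (\ref{star}), we get $\sigma\ge20\#\mathcal I/j$, as required.

Next, a given star is very unlikely to have a point of $\Xi$ in each of its cells. Choose such points, and partition the indices according to which point is chosen. The point belonging to a block $\mathcal I$ lies in a set of measure at most $|I|D^{-10\#\mathcal I/j}$, by (\ref{star}). There are at most $j^j$ partitions, so by (A) the probability is at most
\begin{align*}
j^{O(j)}D^{-10}=D^{-10+o(1)}.
\end{align*}
Let $S^*$ be the union of the cores of those stars all of whose cells meet $\Xi$. A point of $W$ lies in the core of at most $\ell^{O(j)}=D^{o(1)}$ stars. Hence $\E|S^*|\le D^{-8}$, and $|S^*|\le D^{-3}$ outside an event of probability $D^{-5}$.

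For $\MM\subset\mathcal A$, let $S_\MM$ be the union of the cores of the stars made of cells of $\MM$, replaced by the empty set if its measure exceeds $D^{-3}$. Choose a star as above for each rigid point, and let $\MM$ consist of the cells used. Then $\#\MM\le j\mathcal R$, and every cell of $\MM$ meets $\Xi$. So when $|S^*|\le D^{-3}$, the set $S_\MM$ contains all the rigid points. Also
\begin{align*}
\E\#\mathcal A\le K^2(n+1)\sum_{d,p}|B_{d,p}|\le\ell^{O(1)}|W|.
\end{align*}
Lemma \ref{container} with $\gamma=\exp(-\log^2\ell)$ now gives
\begin{align*}
\E\mathcal R\le O(K^{-4}|W|)+\frac{j\log^2\ell}{\ell}\,\E\mathcal R,
\end{align*}
and (\ref{rigid}) follows.

To finish the proof, define for $z\in\Xi$
\begin{align*}
\nu_z(d)=\frac{\pi_dX_d1_{B_d}(z)}{\de(u)},\qquad X_d=\theta^{1-r}\prod_{i=1}^{r-1}\big(\Xi(B_d)-i\big).
\end{align*}
The quantity to be estimated is
\begin{align}\label{target}
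\theta^{-1}\,\E\sum_{z\in\Xi}\de(u)\,\nu_z\{d:\ z\notin B_d^n\}.
\end{align}
By (\ref{rigid}) and (\ref{sizes}), the rigid points contribute $\ll K\ell^4K^{-4}=o(1)$.

Call $d$ \emph{crowded} for $z$ if, for some $\be\in\mathcal B$, its $\sim_\be$ class has $\nu_z$-mass greater than $\ep\be/600$. Suppose $z$ is not rigid. Then the uncrowded $d$ with $z\notin B_d^n$ have total mass at most $\ep$, since otherwise normalizing $\nu_z$ on them would show that $z$ is rigid. By (\ref{sizes}) these terms contribute at most $\ep|I|$ to (\ref{target}).

The crowded terms contribute at most
\begin{align}\label{crowded}
\sum_{\be\in\mathcal B}\frac{600}{\ep\be\theta}\sum_{d\sim_\be d'}\pi_d\pi_{d'}\ \E\sum_{z\in\Xi\cap B_d\cap B_{d'}}\frac{X_dX_{d'}}{\de(u)}.
\end{align}
Sort the two tuples counted by $X_d$ and $X_{d'}$ by the number $i$ of points they share. By (A) and (\ref{sizes}), the expectation in (\ref{crowded}) is
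\begin{align*}
\ll\sum_{i=0}^{r-1}\Big(\frac{|B_d\cap B_{d'}|}{\theta^2}\Big)^i\int_{B_d\cap B_{d'}}\frac{\dd z}{\de(u)},
\end{align*}
with a constant depending only on $C$, $k$ and $I$. Unless $d\sim_{\be_0}d'$, the least common multiple of $d$ and $d'$ is at least $Dw_0$. In that case $|B_d\cap B_{d'}|\le|I|/w_0$, and the sum over $i$ is $1+o(1)$. In every case that sum is $\ll\theta^{-r}$. By Lemma \ref{family}(iv), (\ref{crowded}) is therefore
\begin{align*}
\ll\sum_{\be\in\mathcal B}\frac{\ep^2\be^A+\theta^{-r}\be_0^A}{\ep\be}=O(\ep)+o(1),
\end{align*}
again with a constant depending only on $C$, $k$ and $I$.
\endproof

\subsection*{Back to the proof}

Let $\EE$ denote expectation in which $d$ is also random, with law $(\pi_d)$, independently of everything else. Write $\Lambda(\psi)=\int\psi\dd\Lambda$. Put
\begin{align*}
\psi_d^i=\phi_d1_{B_d^i},\qquad\Delta_i=\EE\,\Xi(B_d^i\setminus B_d^{i+1}),\qquad\mathcal E_i=\EE\,\Lambda_i(\psi_d^i)^2.
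\end{align*}
Then $\sum_i\Delta_i\le|I|$ and $0\le\mathcal E_i\le K$. Since $\psi_d^i$ is $\FF_i$-measurable,
\begin{align*}
\EE\big(\Lambda_{i+1}(\psi_d^i)-\Lambda_i(\psi_d^i)\big)^2=\EE\,\Lambda_{i+1}(\psi_d^i)^2-\mathcal E_i\le\mathcal E_{i+1}-\mathcal E_i+K\Delta_i.
\end{align*}
Summing over $0\le i<n$, we find an $i$ with
\begin{align}\label{stable}
\Delta_i+\EE\big(\Lambda_{i+1}(\psi_d^i)-\Lambda_i(\psi_d^i)\big)^2\ll K^{-3}.
\end{align}

Fix this $i$, and put $\psi_d=\psi_d^i$ and $L_d=\Lambda_i(\psi_d)$. Let $\Sigma_{d,r}$ be the sum of $\psi_d(z_1)\cdots\psi_d(z_r)$ over tuples of distinct points of $\Xi$, with $\Sigma_{d,0}=1$. By (\ref{copies}) and Lemma \ref{heavy},
\begin{align*}
\EE\,\Sigma_{d,r}=\rho_{1,r}[\phi]+O(\ep)+o(1)\qquad(1\le r\le k).
\end{align*}
We will prove that for $a,r\ge0$ with $a+r<k$,
\begin{align}\label{step}
\EE\,L_d^a\Sigma_{d,r+1}=\EE\,L_d^{a+1}\Sigma_{d,r}+o(1).
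\end{align}
Iterating gives $\EE\,\Sigma_{d,r}=\EE\,L_d^r+o(1)$. As $\ep$ is arbitrary, this proves Proposition \ref{prop} with $L=L_d$.

Say that $z,z'\in B_d$ are \emph{$d$-apart} if no cell $B_{d,p}$ contains both. No point is $d$-apart from itself, because $b\ge1$. For $z\in B_d$ and $\Gamma\subset\Xi$, let $T_d(z,\Gamma)$ be the sum of $\psi_d(z_1)\cdots\psi_d(z_r)$ over tuples of distinct points of $\Gamma\cap B_d$ that are all $d$-apart from $z$. For $z\in W$ define
\begin{align*}
G(z,\Gamma)=\frac1{\de(u)}\sum_{d:\ z\in B_d}\pi_dL_d^a\,\psi_d(z)\,T_d(z,\Gamma),
\end{align*}
so that $|G(z,\Gamma)|\le K$. We compare the three functions
\begin{align*}
G(z)=G(z,\Xi),\qquad\widetilde G(z)=\eta^{-r}G(z,F_{i+1}),\qquad\overline G(z)=\E\big(G(z)\mid\FF_{i+1}\big).
\end{align*}
For a given $d$, two distinct points of $\Xi$ share a cell with probability $\ll\sum_{p>w_0}p^{-2}$. Hence
\begin{align}\label{first}
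\EE\,L_d^a\Sigma_{d,r+1}=\E\sum_{z\in\Xi}\de(u)G(z)+o(1).
\end{align}

We claim that $G$ may be replaced by $\overline G$ in (\ref{first}). Condition on $\Xi$ and $\FF_i$, and fix $z\in W$. Then $\widetilde G(z)$ has mean $G(z)$. Group its terms by the $\sim_{\be_0}$ class of $d$. If $z'=(t',u')$ is $d$-apart from $z$, then each prime in $(w_0,D]$ divides $\gcd(u,u')$ and $d$ to the same power. So $z'$ determines the class of $d$. Different groups therefore involve disjoint sets of points, and are independent.

Each group is bounded by $K\eta^{-r}$ times its weight $\sum\pi_d/\de(u)$. The weights sum to at most $1$, and by Lemma \ref{family}(iv) each is at most $\be_0^A\ll K^{-30k}$. So the squares of these bounds sum to $O(K^{-5k})$, and Hoeffding's inequality gives
\begin{align}\label{hoeff}
\Prob\big(|\widetilde G(z)-G(z)|>1/\ell\ \big|\ \Xi,\FF_i\big)\le e^{-\ell^2}.
\end{align}

Let $S$ be the set of $z\in W$ with $|\widetilde G(z)-\overline G(z)|>2/\ell$. This set is $\FF_{i+1}$-measurable. We have $\widetilde G-\overline G=\E(\widetilde G-G\mid\FF_{i+1})$, so (\ref{hoeff}) and Markov's inequality give $\Prob(z\in S)\le\ell^{O(1)}e^{-\ell^2}$ for each $z$. Hence $|S|\le D^{-3}$ outside an event of probability $D^{-5}$. Replace $S$ by the empty set on that event and apply Lemma \ref{container} with $\mathcal A$ empty. We obtain $\E\,\Xi(S)\ll K^{-4}|W|$.

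We also apply (\ref{hoeff}) at each point of $\Xi$. Outside an event of probability $D^2e^{-\ell^2}$, every $z\in\Xi\setminus S$ then has $|G(z)-\overline G(z)|\le3/\ell$. Since $|G|$ and $|\overline G|$ are at most $K$, (\ref{sizes}) gives
\begin{align*}
\E\sum_{z\in\Xi}\de(u)\big|G(z)-\overline G(z)\big|\ll\frac1\ell+K\ell^4K^{-4}=o(1).
\end{align*}
This proves the claim.

Both $\overline G$ and $\Lambda_{i+1}$ are $\FF_{i+1}$-measurable. Therefore
\begin{align*}
\E\sum_{z\in\Xi}\de(u)\overline G(z)&=\E\int\de\,\overline G\dd\Lambda_{i+1}=\E\int\de\,G\dd\Lambda_{i+1}\\
&=\EE\,L_d^a\int\psi_d(z)T_d(z,\Xi)\dd\Lambda_{i+1}(z).
\end{align*}
In the last integral we replace $T_d(z,\Xi)$ by $\Sigma_{d,r}$. On $B_d^i\setminus B_d^{i+1}$ this costs at most $K\Delta_i=o(1)$. In general,
\begin{align*}
|T_d(z,\Xi)-\Sigma_{d,r}|\le\ell^{3r}\sum_{p:\ z\in B_{d,p}}\Xi(B_{d,p}).
\end{align*}
Every cell $B_{d,p}$ meeting $B_d^{i+1}$ has $\Lambda_{i+1}(B_{d,p})<K^{-2}$, and $\sum_p\Xi(B_{d,p})\le\ell^3$. So on $B_d^{i+1}$ the cost is at most $K^{-1}$.

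We have shown that the left side of (\ref{step}) equals $\EE\,L_d^a\,\Lambda_{i+1}(\psi_d)\,\Sigma_{d,r}+o(1)$. By (\ref{stable}), replacing $\Lambda_{i+1}(\psi_d)$ with $L_d$ costs $O(K\cdot K^{-3/2})$. This proves (\ref{step}), and with it Proposition \ref{prop} and Theorem \ref{crit}.

\section{Proof of Theorem \ref{lln}}\label{sec4}

We follow the decomposition of Matom\"aki and Radziwi{\l}{\l} \cite{mr}, using Lemma \ref{pairs} to account for the sparsity of $\NN$. The notation of Section \ref{sec3} is no longer in force. Implied constants are absolute once $x$ is large in terms of the fixed parameters.

\begin{lemma}\label{mvt}
Let $Y=x^{1+o(1)}$ and $2\le\Theta\le x^{o(1)}$. Let
\begin{align*}
G(t)=H\sum_{P<p\le Q}\ \sum_{a:\ Y\le ap\le\Theta Y}\frac{c(a,p)}{(ap)^{1+it}},\qquad|c(a,p)|\le c(a).
\end{align*}
Suppose that $\sum_{A\le a<2A}c(a)^2\le\kappa_1A$ for $A\ge Y/Q$, and that $\sum_ac(a)/\varphi(a)\le\kappa_2\log(Q/P)$. Then for $T\ge1$,
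\begin{align*}
\int_{-T}^T|G(t)|^2\dd t\ll\kappa_1\frac{TH}Y+\kappa_2^2\log\Theta.
\end{align*}
\end{lemma}

\proof Write $G(t)=\sum b_nn^{-it}$. Majorizing $[-T,T]$ by a Fej\'er kernel bounds the integral by
\begin{align*}
\ll T\sum_{|\log(n/n')|\le1/T}|b_nb_{n'}|.
\end{align*}
Each $n$ determines $p$, so the diagonal contributes $\ll TH^2\sum_p\kappa_1/(pY)=\kappa_1TH/Y$. By Lemma \ref{pairs}, the other terms with $n$ in a given dyadic interval contribute
\begin{align*}
\ll\frac{H^2}{\log^2x}\Big(\sum_a\frac{c(a)}{\varphi(a)}\Big)^2\ll\kappa_2^2.
\end{align*}
\endproof

We use two classical facts about the zeros $\be+i\gamma$ of $\zeta$ with $|\gamma|\le x$; see \cite[Chapters 11 and 12]{topics}. First, $\be\le1-(\log x)^{-3/4}$ for large $x$. Second, the number of such zeros with $\be\ge\sigma\ge1/2$ is $\ll x^{c(1-\sigma)^{3/2}}(\log x)^c$, for an absolute constant $c$. Fix an absolute $\al\in(0,1/10)$ so small that this number is $\ll x^{1-\sigma}(\log x)^c$ when $\sigma\ge1-2\al$.

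Let $K$ be a large constant and put $X=sx$. We may assume that
\begin{align}\label{cut}
Q\le x/(\log x)^{K^3}.
\end{align}
Indeed, by (\ref{range2}), lowering $Q$ to this value changes $H$ by a factor $1+o(1)$ and removes $o(X/H)$ elements of $\NN\cap[1,3X]$.

Fix a smooth function $0\le\Phi\le1$, supported in $[1/2,4]$ and equal to $1$ on $[1,3]$. Put
\begin{align*}
F(t)=H\sum_{n\in\NN}\frac{\Phi(n/X)}{n^{1+it}},\qquad F_0(t)=\int_0^\infty\frac{\Phi(v/X)}{v^{1+it}}\dd v.
\end{align*}
Plancherel's theorem, applied as in the proof of \cite[Lemma 14]{mr}, gives
\begin{align}\label{pars}
&\frac1X\int_X^{2X}\Big|\frac1h\#\big(\NN\cap(\xi,\xi+hH]\big)-1\Big|^2\dd\xi\\
&\nonumber\qquad\ll\int_{-\infty}^\infty|F(t)-F_0(t)|^2\min\Big(1,\frac{X}{hH|t|}\Big)^2\dd t+o(1).
\end{align}

Put $T_0=(\log x)^{10}$ and $T_1=X/(H\sqrt h)$. Write $n=ap$, and for each $p$ compare the sum over $a$ with an integral. This gives $F(t)-F_0(t)\ll(1+|t|)Q/X$, so by (\ref{cut}) the range $|t|\le T_0$ contributes $o(1)$ to (\ref{pars}). Outside this range we may drop $F_0(t)\ll t^{-2}$. Lemma \ref{mvt} gives $\int_{-T}^T|F|^2\ll1+TH/X$, so the range $|t|\ge T_1$ contributes $O(1/h)$. It therefore suffices to prove, for $h$ large in terms of $K$, that
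\begin{align}\label{goal}
\int_{T_0\le|t|\le T_1}|F(t)|^2\dd t\ll\frac1{\log K}.
\end{align}

Let $J$ be the least integer with $K(2J)^3>\frac12\log_3x$. Define intervals $(R_j,S_j]$ by
\begin{align*}
&\log_2R_j=K(2j-1)^3,\qquad\log_2S_j=K(2j)^3\qquad(1\le j<J),\\
&R_J=(\log x)^K,\qquad S_J=(\log x)^{K^2}.
\end{align*}
Put $\LL_j=\sum_{R_j<q\le S_j}1/q$. Then $\sum_j1/\LL_j\ll1/\log K$. For $2\le j\le J$ we have
\begin{align}\label{growth}
\ep_j:=\frac{\log_2S_j}{\log R_{j-1}}+\frac{\log S_{j-1}}{\log R_j}\le\frac{\al}{24j^2}.
\end{align}
For $j<J$ this holds because $K$ is large. For $j=J$ it follows from
\begin{align*}
(\log_2x)^{1/3}\le\log R_{J-1}\le\log S_{J-1}\le(\log_2x)^{1/2}.
\end{align*}

Split $(R_j,S_j]$ into at most $(\log S_j)^2$ intervals $(U,U']$ with $U'/U\le1+1/\LL_j$. Call these the blocks of level $j$. Define
\begin{align*}
A_U(t)=\sum_{U<q\le U'}\frac1{q^{1+it}},\qquad M_U(t)=H\sum_{m\in\NN}\frac{\Phi(Um/X)}{m^{1+it}},\qquad F_j=\frac1{\LL_j}\sum_UA_UM_U,
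\end{align*}
where the last sum is over the blocks of level $j$.

Let $\LL_jw_j(a)$ be the number of primes in $(R_j,S_j]$ dividing $a$. The coefficient of $H(ap)^{-1-it}$ in $F-F_j$ is $\ll|w_j(a)-1|+1/\LL_j$, and it vanishes unless $X/2\le ap\le8X$. By (\ref{cut}) and the Tur\'an--Kubilius inequality, Lemma \ref{mvt} applies with $\kappa_1,\kappa_2^2\ll1/\LL_j$. Hence
\begin{align}\label{approx}
\sum_{j\le J}\int_{-T_1}^{T_1}|F-F_j|^2\dd t\ll\frac1{\log K}.
\end{align}

Put $\al_j=\al j/(j+1)$. For $T_0\le|t|\le T_1$, place $t$ in $\mathcal T_j$ if $j$ is the least level at which every block satisfies $|A_U(t)|\le U^{-\al_j}$. Place $t$ in $\mathcal U$ if there is no such level.

Assume $h\ge S_1^2$. For blocks of level $1$, Lemma \ref{mvt} with $Y=X/(2U)$ gives $\int_{-T_1}^{T_1}|M_U|^2\ll1$. Therefore
\begin{align*}
\int_{\mathcal T_1}|F_1|^2\dd t\ll(\log S_1)^4R_1^{-\al}\ll1/K.
\end{align*}

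Let $j\ge2$. For each $t\in\mathcal T_j$, some block $(V,V']$ of level $j-1$ has $|A_V(t)|>V^{-\al_{j-1}}$. Put $l=\lceil\log U/\log V\rceil$, so that $U\le V^l\le UV$. Then
\begin{align*}
\int_{\mathcal T_j}|F_j|^2\dd t\le(\log S_j)^6\max_{U,V}U^{-2\al_j}(UV)^{2\al_{j-1}}\int_{-T_1}^{T_1}|A_V^lM_U|^2\dd t.
\end{align*}
Apply Lemma \ref{mvt} with $Y=X/2$ and $\Theta=2^{l+3}V$. Here $c(a)$ counts the factorizations $a=q_1\cdots q_la'$ with $q_i\in(V,V']$ and $X/(2UQ)\le a'\le4X/(UP)$. We have $\varphi(a)\ge\varphi(a')\prod(q_i-1)$ and $\sum_{V<q\le V'}1/(q-1)\le1$, so $\kappa_2\ll1$. Also $c(a)$ is at most $l!$ times the number of divisors of $a$ composed of primes in $(V,V']$. That number has mean square $O(1)$, so $\kappa_1\ll l!^2$.

By the definition of $\ep_j$ we have $\log S_j\le U^{\ep_j}$, $V\le U^{\ep_j}$ and $l!^2\le U^{4\ep_j}$. Since $2(\al_j-\al_{j-1})\ge\al/j^2$, (\ref{growth}) gives
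\begin{align*}
\int_{\mathcal T_j}|F_j|^2\dd t\ll\max_UU^{12\ep_j-\al/j^2}\le R_j^{-\al/(2j^2)}\le S_{j-1}^{-12}.
\end{align*}
The sum of these bounds is $O(1/K)$. In view of (\ref{approx}), it remains to treat $\mathcal U$.

For a block of level $J$, put $l=\lceil\log X/\log U\rceil$. The usual mean value theorem for Dirichlet polynomials gives
\begin{align*}
\int_{-X}^X|A_U|^{2l}\dd t\ll2^ll!\le X^{1/K+o(1)}.
\end{align*}
So $|A_U(t)|>U^{-\al}$ on a subset of $[-X,X]$ of measure at most $X^{2\al+1/K+o(1)}$. For large $K$ it follows that $|\mathcal U|\le x^{3\al}$.

Let $P\le N<N'\le\min(8N,x)$ and $1\le|t|\le x/2$. Apply Perron's formula, truncated at height about $x^{1/2}$, and move the contour past the critical strip. This gives
\begin{align*}
\sum_{N<n\le N'}\frac{\Lambda(n)}{n^{1+it}}\ll B(t):=\frac1{|t|}+x^{-1/3}+\sum_{|\gamma|\le x}\frac{P^{\be-1}}{1+|\gamma-t|},
\end{align*}
where $\Lambda$ is now the von Mangoldt function. Write $n=ap$ in $F$, fix $a$, and use partial summation in $p$. Since $H\sum1/a\ll\log x$ over the relevant $a$, we get $F(t)\ll B(t)\log x$ on $\mathcal U$.

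Separate the zeros according to whether $\be\le1-2\al$, and use Cauchy--Schwarz for the remaining ones. We obtain
\begin{align*}
\int_{\mathcal U}B(t)^2\dd t\ll\frac1{T_0}+x^{3\al}\big(x^{-2/3}+P^{-4\al}\log^4x\big)+\log^3x\sum_{\substack{|\gamma|\le x\\ \be>1-2\al}}P^{2\be-2}.
\end{align*}
As $P=x^{1-o(1)}$, the middle term is $\ll x^{-\al/2}$. By the two facts about zeros, the last term is $\ll(\log x)^{O(1)}\exp(-\frac12(\log x)^{1/4})$. Hence $\int_{\mathcal U}|F|^2\dd t=o(1)$. This proves (\ref{goal}) and Theorem \ref{lln}.

\end{document}
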